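\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb CP}
\newcommand{\HP}{\mathbb HP}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\hB}{\widehat B}
\newcommand{\Hom}{\operatorname{Hom}}

\title{The classification of $1$-connected $8$-manifolds with torsion free second homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\centerline{Abstract}
We classify closed smooth $1$-connected $8$-manifolds with torsion free second homology up to diffeomorphism. The manifolds need not be spin and their third homology is arbitrary. Beyond cohomological data there is a single invariant. It is an orbit in an abelian group given by explicit generators and relations, and all values occur. We derive this from a diffeomorphism criterion and a realization theorem which hold for all $1$-connected $8$-manifolds. The criterion uses characteristic numbers of $10$-manifolds with corners.}

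\section{Introduction}

Kreck \cite{K18} gave a criterion, in terms of relative characteristic numbers, for two $1$-connected $7$-manifolds with torsion free second homology to be diffeomorphic. We prove a criterion for arbitrary $1$-connected $8$-manifolds (Theorem \ref{main}). When the second homology is torsion free we evaluate it completely, and we state this classification first. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve the orientation.

Let $M$ be a closed $1$-connected $8$-manifold with $H_2(M)$ torsion free. Choose a lift $w\in H^2(M)$ of $w_2(M)$, with $w=0$ if $M$ is spin, and let $L_w$ be the complex line bundle with Chern class $w$. Let $p\in H^4(M)$ be the spin Pontrjagin class of $TM-L_w$, so that $p_1=2p+w^2$.

A {\bf system} $S$ consists of finitely generated abelian groups $A$, $C$, $H$ with $A$ and $C$ free, an element $w\in A$ which is zero or not divisible by $2$, a homomorphism $S^2A\oplus\Z p\to H$, and a symmetric bilinear form $\lambda\colon H\times H\to\Z$. A {\bf marking} of $M$ by $S$ identifies $A,C,H$ with $H^2(M),H^3(M),H^4(M)$, and the remaining data with a lift of $w_2$, the cup product, the class $p$ and the intersection form. We call $S$ {\bf admissible} if $\lambda$ is unimodular on $H/\text{torsion}$ and, with $\sigma$ its signature,
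\begin{itemize}
\item[(A1)] $\lambda(x_1x_2,x_3x_4)$ is symmetric in $x_1,\dots,x_4\in A$, and $\lambda(h,h)\equiv\lambda(h,p+w^2)$ mod $2$ for all $h$;
\item[(A2)] for all $c\in w+2A$, with $p_1=2p+w^2$ and products evaluated by $\lambda$,
$$\frac{c^4}{384}-\frac{c^2p_1}{192}+\frac{p_1^2-4\sigma}{896}\in\Z .$$
\end{itemize}

Choose a finitely generated free abelian group $F$ and extend the given homomorphism to a surjection $P:=S^2A\oplus\Z p\oplus F\to H$. Let $K$ be its kernel, put $Y:=C\oplus K$, and write $y\mapsto k_y$ for the projection $Y\to K\subset P$. The group $\Gamma:=\Hom(K,C)$ acts on $Y$ by $y\mapsto y+\varphi(k_y)$. Let $\cT$ be the group of triples $(\tau,\kappa,q)$, where
\begin{itemize}
\item $\tau\colon A\times Y\times Y\to\Z$ is trilinear and alternating on $Y\times Y$;
\item $\kappa\colon A\times Y\to\Z/2$ is linear in the first variable, and $\kappa(x,y+y')=\kappa(x,y)+\kappa(x,y')+\tau(x,y,y')$;
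\item $q\colon Y\to\Z/4$ reduces mod $2$ to $\kappa(w,-)$, and $q(y+y')-q(y)-q(y')$ is bilinear.
\end{itemize}

There are two kinds of relations. Let $b$ consist of a homomorphism
$$\big(S^3A\oplus A\otimes(\Z p\oplus F)\big)\otimes Y\to\Z$$
and a homomorphism $(\Z p\oplus F)\otimes Y\to\Z/2$. We write the second as $h\otimes y\mapsto b(Sq^2h\otimes y)$, and extend this notation to all $h\in P$ by $Sq^2(xx')=x^2x'+xx'^2$. Define $r_b=(\tau,\kappa,q)\in\cT$ by
\begin{align*}
\tau(x,y,y')&=b(xk_y\otimes y')-b(xk_{y'}\otimes y),\\
\kappa(x,y)&=b\big(x(p+k_y+w^2+wx)\otimes y\big),\\
q(y)&=b\big(w(p-k_y)\otimes y\big)+2\,b\big((Sq^2(p+k_y)+w^3)\otimes y\big).
\end{align*}
Let $U$ be the set of homomorphisms $u\colon P\to\Z$ with $u(p)=1$ and $u(S^2A)=0$. For $u\in U$ define $r_u=(0,0,q)$ by $q(y)=u(k_y)(u(k_y)-1)$. Finally put
$$\cQ:=\begin{cases}\cT/\langle r_b\rangle&\text{if }w\ne0,\\ \cT/\langle r_b,r_u\rangle&\text{if }w=0.\end{cases}$$
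The action of $\Gamma$ on $Y$ induces an action on $\cQ$.

\begin{theorem}\label{class}
a) A system $S$ marks a closed $1$-connected $8$-manifold with torsion free second homology if and only if it is admissible.

b) Let $S$ be admissible, and fix a manifold $M_0$ marked by the system obtained from $S$ by setting $C=0$. There is an invariant $s(M)\in\cQ/\Gamma$, defined relative to $M_0$, which gives a bijection
$$\{\text{manifolds marked by }S\}/\text{marked diffeomorphism}\ \longrightarrow\ \cQ/\Gamma .$$
\end{theorem}

Thus two such manifolds are diffeomorphic if and only if they have markings by the same system with the same value of $s$. The component $\tau$ records the cup products $H^2\times H^3\times H^3\to\Z$ and integral versions of the Massey products (Proposition \ref{products}). The rest of $s$ is $2$-primary torsion.

We give two consequences. The first is an analogue of the theorems of Wall and Jupp on $6$-manifolds.

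\begin{corollary}\label{wall}
Let $M$ and $M'$ be closed $1$-connected $8$-manifolds with torsion free homology. Suppose that $S^2H^2(M)\oplus\Z p\to H^4(M)$ is split injective. Then every ring isomorphism $H^*(M')\to H^*(M)$ which preserves the orientation, $w_2$ and $p_1$, and commutes with $Sq^2$, is induced by a diffeomorphism.
\end{corollary}

\begin{corollary}\label{count}
There are exactly $66$ oriented diffeomorphism types of closed $1$-connected spin $8$-manifolds with the homology of $S^2\times S^6\,\sharp\,S^3\times S^5$.
\end{corollary}

We turn to the main theorem, in which $H_2(M)$ is arbitrary. Let $B\to BO$ be a fibration with $B$ $1$-connected and of finite type. Let $\pi$ be a finitely generated abelian group, let $\cK:=K(\pi,4)$, and let $\hB$ be the homotopy fibre of a map $k\colon B\to\cK$. We assume that $H^4(B)\to H^4(\hB)$ is onto. A {\bf polarization} of a closed $8$-manifold $M$ is a normal structure $M\to\hB$ which is a $4$-equivalence and induces an isomorphism on $H^4$.

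A {\bf double bordism} between closed $8$-dimensional $\hB$-manifolds $M$ and $M'$ consists of the following data:
\begin{itemize}
\item a $10$-dimensional $B$-manifold $V$ whose boundary is the union of two $B$-bordisms $W$ and $W'$ along the corner $\partial W=M\sqcup-M'$;
\item a map $z\colon V\to\cK$ with homotopies $k|_W\simeq z|_W$ and $z|_{W'}\simeq0$, whose composite on the corner is the null homotopy given by the $\hB$-structures.
\end{itemize}
Since $z$ vanishes on $W'$ and $z-k$ vanishes on $W$, the pair $(z,z-k)$ gives a map
$$(V,\partial V)\to B\times(\cK\times\cK,\cK\vee\cK).$$
We say that the {\bf characteristic numbers of $V$ vanish} if this map sends the fundamental class to zero. If $H_2(B)$ and $\pi$ are free, this means the vanishing of
\begin{equation}\label{numbers}
\begin{aligned}
t(x,y,y')&:=\langle x\,z_y\,(z_{y'}-k_{y'}),[V,\partial V]\rangle\in\Z,\\
\vartheta(y,y')&:=\langle z_y\,Sq^2(z_{y'}-k_{y'}),[V,\partial V]\rangle\in\Z/2 .
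\end{aligned}
\end{equation}
Here $x\in H^2(B)$ and $y,y'\in\Hom(\pi,\Z)$, and $z_y$ denotes the integral class $y_*z$.

\begin{theorem}\label{main}
a) Every closed $1$-connected $8$-manifold has a polarization in which $B$ is the product of its normal $2$-type and some $K(\Z^m,4)$.

b) Two manifolds polarized in $\hB$ are diffeomorphic, compatibly with the polarizations, if and only if there is a double bordism between them whose characteristic numbers vanish.

c) The bordism class gives a bijection from the diffeomorphism classes of polarized manifolds to the set of $\omega\in\Omega_8(\hB)$ with the following two properties: the cap product with $\omega$ maps $H^4(\hB)$ onto $H_4(\hB)$, and the signature of $\omega$ equals that of the resulting form on $H^4(\hB)$. These properties depend only on the image of $\omega$ in $\Omega_8(B)$.
\end{theorem}

The invariant $s$ is built from the numbers \eqref{numbers}. If $H_2(M)$ has torsion, we do not determine the indeterminacy of the characteristic numbers in closed form.

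In dimension $8$, Wall \cite{Wa} classified the $3$-connected manifolds up to connected sum with the exotic sphere; for their inertia groups see \cite{N}. Manifolds with vanishing odd homology were studied by Schmitt \cite{Sch} and Nagy \cite{Nth}, those with the homology of $S^3\times S^5$ by Wang \cite{Wang}, and complete intersections by Crowley and Nagy \cite{CN}. Nagy and Nordstr\"om \cite{NN} study the rational homotopy type and the classification up to finite ambiguity.

Our framework is Kreck's modified surgery \cite{K99}, and the enrichment of the normal $2$-type by $K(\Z^m,4)$ is taken from \cite{K18}. For free $H_4(\hB)$, the injectivity in part c) is a special case of Nagy's Q-form theorem (\cite{N}, Theorem 1.2). Proposition \ref{seq} below is a fibrewise form of the fibration of Barcus and Meyer \cite{BM}. Characteristic numbers of manifolds with corners were used for framed bordism by Laures \cite{L}. The computations rest on results of Milgram \cite{Mi} and Stong \cite{St}.

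\section{Main theorem}

We use the language of \cite{K99}. Let $MB$ be the Thom spectrum of $B$. For a pointed space $Z$ put $\Omega_j(B;Z):=\pi_j(MB\wedge Z)$, so that $\Omega_j(B\times Z)=\Omega_j(B)\oplus\Omega_j(B;Z)$.

\begin{proposition}\label{seq}
There is an exact sequence, natural in $(B,\pi,k)$,
\begin{multline*}
\Omega_{10}(B;\cK)\xrightarrow{\ \Delta\ }\Omega_{10}(B;\cK\wedge\cK)\xrightarrow{\ \partial\ }\Omega_9(B,\hB)\to\Omega_9(B;\cK)\\
\to\Omega_9(B;\cK\wedge\cK)\to\Omega_8(B,\hB)\to\Omega_8(B;\cK).
\end{multline*}
The map $\Delta$ is induced by $z\mapsto(z,z-k)$, and the maps $\Omega_j(B,\hB)\to\Omega_j(B;\cK)$ are induced by $k$. A double bordism satisfies $\partial[V]=[W]$. The group $\Omega_{10}(B;\cK\wedge\cK)$ is detected by ordinary homology.
\end{proposition}

\begin{proof}
Let $X=B\times\cK$ and $X'=B\times\cK\times\cK$. The map $X\to X'$, $(b,z)\mapsto(b,z,z-k(b))$, is a graph and hence $3$-connected. Let $Z\to X$ be the homotopy pullback of $Z'=B\times(\cK\vee\cK)$. The two wedge summands pull back to the sections $B_0=\{z=0\}$ and $B_k=\{z=k\}$, and the wedge point pulls back to $\hB$. So $Z$ is the double mapping cylinder of $B_0\leftarrow\hB\to B_k$.

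The homotopy fibre of $Z'\to X'$ is the join $J=K(\pi,3)*K(\pi,3)$, which is $6$-connected. The relative homology of the map of pairs $(X,Z)\to(X',Z')$ is computed by a Serre spectral sequence with $E^2_{i,j}=H_i(X',X;\tilde H_{j-1}(J))$. These groups vanish unless $i\ge4$ and $j\ge8$. By the Thom isomorphism and the Hurewicz theorem,
$$\Omega_j(X,Z)\cong\Omega_j(X',Z')=\Omega_j(B;\cK\wedge\cK)\qquad\text{for }j\le10 .$$
We also have $\Omega_j(X,B_0)=\Omega_j(B;\cK)$ and, by excision, $\Omega_j(Z,B_0)=\Omega_j(B,\hB)$. Our sequence is that of the triple $(X,Z,B_0)$. A double bordism is a singular manifold in $(X,Z)$ with $W'$ mapping to $B_0$ and $W$ mapping to $B_k$, so $\partial[V]=[W]$.

Finally, $\Sigma^\infty\cK\to\Sigma^4H\pi$ is $8$-connected. Hence
\begin{equation}\label{stable}
\Omega_j(B;\cK\wedge\cK)=\pi_{j-8}(MB\wedge H\pi\wedge H\pi)\qquad\text{for }j\le10 .
\end{equation}
The Hurewicz map of an $H\Z$-module spectrum is injective, which gives the last statement.
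\end{proof}

Suppose that $\pi$ and $H_2(B)$ are free. We have $H_1(H\Z)=0$, and $H_2(H\Z)=\Z/2$ is detected by $Sq^2$. So \eqref{stable} gives
\begin{equation}\label{smash}
\Omega_9(B;\cK\wedge\cK)=0,\qquad\Omega_{10}(B;\cK\wedge\cK)=(H_2(B)\oplus\Z/2)\otimes\pi\otimes\pi .
\end{equation}
The numbers \eqref{numbers} identify the second group with the group of all pairs $(t,\vartheta)$ of a trilinear and a bilinear form.

\begin{proof}[Proof of Theorem \ref{main}]
a) Combine a normal $2$-smoothing with $m$ generators of $H^4(M)$. This gives a $3$-equivalence $M\to B$ which is onto on $H^4$. Put $\pi=H_4(B,M)$. The fundamental class in $H^4(B,M;\pi)$ defines $k$ and a lift $M\to\hB$. This is the next Moore--Postnikov stage, so the lift is a $4$-equivalence. In particular $H^4(\hB)\to H^4(M)$ is injective. It is therefore bijective, and $H^4(B)\to H^4(\hB)$ is onto.

c) By Poincar\'e duality the class of a polarized manifold has the two properties. The map $H^4(B)\to H^4(\hB)$ is onto, and $H_4(\hB)\to H_4(B)$ is injective because $H_1(B)=0=H_4(K(\pi,3))$. So the properties can be read off in $B$.

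Suppose that $\omega$ has them. Represent it by a $4$-equivalence $N\to\hB$ (\cite{K99}, Proposition 4). Let $I\subset H_4(N)$ be the Poincar\'e dual of the image of $H^4(\hB)$, and let $R$ be the kernel of $H_4(N)\to H_4(\hB)$. Then $I$ is orthogonal to $R$, and $I+R=H_4(N)$ by the first property. So modulo torsion both subgroups are unimodular, and $R$ has signature zero by the second property.

Since $\pi_5(\hB,N)\cong H_5(\hB,N)$, every element of $R$ is represented by an embedded sphere which is null homotopic in $\hB$. Its normal bundle is stably trivial. So the form on $R/\text{torsion}$ is even, and hence hyperbolic. Lift a hyperbolic basis to $R$. By the Whitney trick we can represent it by spheres with trivial normal bundles and standard intersections. Surgery on one sphere of each pair is compatible with the $\hB$-structure (\cite{K99}, Lemma 2). It leaves the homology below degree $4$ unchanged and replaces $H_4(N)$ by the orthogonal complement of the basis. For the resulting manifold $M$, the map $H_4(M)\to H_4(\hB)$ is onto with finite kernel. By the universal coefficient theorem $M$ is polarized.

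Now let $W$ be a $\hB$-bordism between polarized manifolds $M$ and $M'$. They have the same Euler characteristic, and we may assume that $W\to\hB$ is a $4$-equivalence. We recall the obstruction in $l_9(1)$ from \cite{K99}, Section 6. Take a disjoint union $E\subset W$ of copies of $S^4\times D^5$ which generate the kernel of $\pi_4(W)\to\pi_4(\hB)$, and let $W_0$ be the complement of its interior. The obstruction is the hyperbolic form $H_4(\partial E)$ together with the half rank direct summand
$$\Lambda=\ker\big(H_4(\partial E)\to H_4(W_0,M)\big).$$
An element of $\Lambda$ is homologous in $W_0$ to a class of $H_4(M)$ which vanishes in $H_4(\hB)$. Such a class is torsion, as $M$ is polarized. So every element of $\Lambda$ has a nonzero multiple which bounds in $W_0$. The intersection form therefore vanishes on $\Lambda$, and so does its quadratic refinement. Thus the obstruction lies in the subgroup $L_9(1)=0$ and is elementary. By \cite{K99}, Theorem 4, $W$ is bordant rel boundary to an $h$-cobordism over $\hB$. This gives a diffeomorphism compatible with the polarizations.

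b) Given a compatible diffeomorphism, take $V=M\times D^2$ and $z=0$. Conversely, if the characteristic numbers of $V$ vanish, Proposition \ref{seq} gives $[W]=0$ in $\Omega_9(B,\hB)$. Then $[M]=[M']$ in $\Omega_8(\hB)$, and c) applies.
\end{proof}

\section{Manifolds with torsion free second homology}

Let $A,w,F,P,Y$ be as in the introduction, and write $G^*=\Hom(G,\Z)$. Put
$$B:=K(A^*,2)\times K(F^*,4)\times BSpin .$$
We map $B$ to $BO$ so that the stable tangent bundle of a $B$-manifold is the sum of $L_w$ and the universal spin bundle. Then
$$H^2(B)=A,\qquad H^4(B)=P,\qquad H_1(B)=H_3(B)=H_5(B)=0 .$$
The map $p\colon BSpin\to K(\Z,4)$ is $8$-connected, and $H_6(K(\Z,4))=\Z/2$ is detected by $Sq^2$. So with $\pi:=Y^*$, the data $b$ of the introduction are exactly the elements of $H_6(B;\pi)$. The homomorphism $y\mapsto k_y$ defines $k\colon B\to\cK$, and hence $\hB$.

Each $u\in U$ determines a map $i_u\colon BSpin\to B$ over $BO$ with $i_u^*h=u(h)p$ for $h\in P$. Let $\eta$ be the nonbounding framed circle, and let $Bott$ be a closed almost parallelizable $8$-manifold of signature $224$. We need the following computation, which is proved in Section 5.

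\begin{theorem}\label{bordism}
Let $B$ be as above, and let $\pi=Y^*$ be any finitely generated free abelian group.

a) An element of $\Omega_8(B)$ is determined by its signature $\sigma$ and its cup product form $\lambda$ on $P$. Every pair of an integer $\sigma$ and a symmetric form $\lambda$ on $P$ which satisfies {\rm(A1)} and {\rm(A2)} occurs.

b) $\Omega_8(B;\cK)$ is detected by the numbers $z_yh$ with $h\in P$, and $z_yz_{y'}$.

c) If $w\neq0$, then $\Omega_9(B;\cK)=0=\Omega_9(B)$. If $w=0$, then $\pi/2=\pi_9^s(\cK)\to\Omega_9(B;\cK)$ is an isomorphism, and $\Omega_9(B)$ is generated by $\eta\times Bott$ and the classes $(i_u)_*[\eta\times\HP^2]$ with $u\in U$.

d) To a closed $10$-dimensional $B$-manifold $X$ with $z\in H^4(X;\pi)$ assign $b=z\cap[X]\in H_6(B;\pi)$ and
$$t_0(x,y,y')=\langle xz_yz_{y'},[X]\rangle,\qquad\vartheta_0(y,y')=\langle z_ySq^2z_{y'},[X]\rangle .$$
A triple $(b,t_0,\vartheta_0)$ occurs if and only if $t_0$ is symmetric in $y,y'$, all $b(wp\otimes y)$ are even, and
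\begin{align}
t_0(x,y,y)&\equiv b\big(x(p+w^2+wx)\otimes y\big)&&\bmod2,\label{wu}\\
t_0(w,y,y)+2\vartheta_0(y,y)&\equiv b(wp\otimes y)+2b\big((Sq^2p+w^3)\otimes y\big)&&\bmod4.\label{four}
\end{align}
For framed $X$, the forms $\vartheta_0$ which occur are the alternating ones.
\end{theorem}

To a pair $(t,\vartheta)$ as in \eqref{numbers} we assign $\Phi(t,\vartheta)=(\tau,\kappa,q)\in\cT$, where
\begin{gather*}
\tau(x,y,y')=t(x,y,y')-t(x,y',y),\qquad\kappa(x,y)=t(x,y,y),\\
q(y)=t(w,y,y)+2\vartheta(y,y).
\end{gather*}

\begin{proposition}\label{kernel}
There is a natural isomorphism
$$\Psi\colon\cQ\to\ker\big(\Omega_8(\hB)\to\Omega_8(B)\big).$$
If a double bordism between $M$ and $M'$ has characteristic numbers $(t,\vartheta)$, then $[M]-[M']=\Psi\Phi(t,\vartheta)$.
\end{proposition}

\begin{proof}
Let $\cT^{ev}\subset\cT$ be the subgroup defined by $q(-y)=q(y)$. The map $q\mapsto(q(y)-q(-y))/2$ identifies $\cT/\cT^{ev}$ with $\Hom(Y,\Z/2)=\pi/2$. It is onto because of the functions $q=n(n-1)$, $n\in\pi$.

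The image of $\Phi$ is $\cT^{ev}$. Indeed, using a basis of $Y$ we find $t$ with prescribed $\tau$ and $\kappa$. The difference $q(y)-t(w,y,y)$ is then twice a function $Y\to\Z/2$. This function has the form $\vartheta(y,y)$ exactly when $q$ is even.

The kernel of $\Phi$ consists of the pairs $(t,\vartheta)$ for which $(0,t,\vartheta)$ satisfies the conditions of Theorem \ref{bordism}\,d). In terms of characteristic numbers, $\Delta$ sends $(b,t_0,\vartheta_0)$ to
$$t=t_0(x,y,y')-b(xk_{y'}\otimes y),\qquad\vartheta=\vartheta_0(y,y')+b(Sq^2k_{y'}\otimes y).$$
So $\ker\Phi$ lies in the image of $\Delta$. By \eqref{wu} and \eqref{four} we have $\Phi\Delta(b,t_0,\vartheta_0)=r_b$. For arbitrary $b$, the class of $r_b$ in $\cT/\cT^{ev}$ is $b(wp\otimes-)$. Hence Proposition \ref{seq} and \eqref{smash} give an exact sequence
\begin{equation}\label{short}
0\to\cT^{ev}/(\cT^{ev}\cap\{r_b\})\to\Omega_9(B,\hB)\to\Omega_9(B;\cK)\to0 .
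\end{equation}

Suppose that $w\neq0$. By Theorem \ref{bordism}\,c), the left hand group is isomorphic to the kernel we want. Since $wp$ is not divisible by $2$, the $r_b$ map onto $\cT/\cT^{ev}$. So the left hand group is $\cQ$.

Suppose now that $w=0$. We have to determine the extension \eqref{short} and the image of $\Omega_9(B)$. Let $\cP$ be the group of functions $\gamma\colon Y\to\Z/2$ for which $\gamma(y+y')-\gamma(y)-\gamma(y')$ is bilinear. We embed it in $\cT$ by $\gamma\mapsto(0,0,2\gamma)$. Then $\cT=\cT^{ev}+\cP$, and $\cP^{ev}:=\cP\cap\cT^{ev}$ is the group of quadratic forms. Put $G(\pi):=\pi_8^s(K(\pi,3))$. Proposition \ref{seq} for a contractible base, together with the framed case of Theorem \ref{bordism}\,d), gives an exact sequence
\begin{equation}\label{framed}
0\to\cP^{ev}\to G(\pi)\to\pi/2\to0 .
\end{equation}
The inclusion of a fibre maps it to \eqref{short}.

Consider the example $B=BSpin$, $\pi=\Z$, $k=p$. Here all $r_b$ vanish, since $y(1+y)$ is even. By the five lemma, $G(\Z)\cong\Omega_9(B,\hB)$. Let $g\in G(\Z)$ correspond to $[\eta\times\HP^2]$. Then $2g=0$. The image of $g$ in $\pi/2$ is nonzero, by Stong's result (S1) quoted in Section 5. So $G(\Z)=(\Z/2)^2$, generated by $g$ and the generator $e$ of $\cP^{ev}$.

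We claim that for all $\pi$ and all $n,n'\in\pi=\Hom(\Z,\pi)$,
\begin{equation}\label{cross}
(n+n')_*g=n_*g+n'_*g+nn',
\end{equation}
where $nn'$ is the quadratic form $y\mapsto n(y)n'(y)$. By naturality we may assume that $n,n'$ is a basis of $\pi$. For $\xi\in G(\Z)$ put $\delta(\xi)=(n+n')_*\xi-n_*\xi-n'_*\xi$. This element lies in $\cP^{ev}$ and is killed by both projections $\pi\to\Z$, so it is $0$ or $nn'$. Clearly $\delta(e)=0$. Let $\xi$ be given by a framing of $SU(3)$ and a generator $a\in H^3(SU(3))$. Then $a\,Sq^2a\ne0$. If $a_1,a_2$ are the two fundamental classes of $K(\pi,3)$, the number $a_1Sq^2a_2$ is therefore nonzero on $\delta(\xi)$. So $\delta\ne0$, which forces $\delta(g)=nn'$.

The functions $\binom n2\in\cP$ satisfy the same identity \eqref{cross}. As $n$ runs through a basis of $\pi$, they form a basis of a complement of $\cP^{ev}$. Hence there is a natural isomorphism $\cP\to G(\pi)$ which is the identity on $\cP^{ev}$ and sends $\binom n2$ to $n_*g$ for every $n$. Together with \eqref{short} and Theorem \ref{bordism}\,c) it gives
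$$\cT/\langle r_b\rangle\cong\Omega_9(B,\hB).$$

The class $\eta\times Bott$ lifts to $\hB$, since $p(Bott)=0$. For $u\in U$ we have $i_u^*k=p\otimes n$, where $n(y)=u(k_y)$. By naturality, $(i_u)_*[\eta\times\HP^2]$ maps to the image of $n_*g$, which corresponds to $r_u$. So the cokernel of $\Omega_9(B)\to\Omega_9(B,\hB)$ is $\cQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The Serre spectral sequence of $K(\pi,3)\to\hB\to B$ gives
$$H^2(\hB)=A,\qquad H^3(\hB)=C,\qquad H^4(\hB)=P/K=H .$$
It also shows that $H^5(\hB)\subset A\otimes Y$ is torsion free. Thus $H_4(\hB)=H^*$. It follows that a $\hB$-structure on a closed $1$-connected $8$-manifold is a polarization if and only if it induces isomorphisms on $H^2$, $H^3$ and $H^4$.

a) Admissibility is necessary, by Poincar\'e duality, the Wu formula $v_4\equiv p+w^2$, and the integrality of the index of the spin$^c$ Dirac operator with canonical class $c$.

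Conversely, let $S$ be admissible. By Theorem \ref{bordism}\,a) there is a unique $\omega_S\in\Omega_8(B)$ whose signature is $\sigma$ and whose form is the pullback of $\lambda$ to $P$. This form vanishes on $K\times P$. So by Theorem \ref{bordism}\,b), $\omega_S$ maps to zero in $\Omega_8(B;\cK)$. By Proposition \ref{seq} and \eqref{smash} it maps to zero in $\Omega_8(B,\hB)$, and hence lifts to $\Omega_8(\hB)$. Since $\lambda$ is unimodular, Theorem \ref{main}\,c) shows that each lift is represented by a unique polarized manifold. This manifold is marked by $S$.

b) A marking of $M$ determines a $B$-structure up to homotopy, and its bordism class is $\omega_S$. The class $k$ vanishes on $M$, so there are lifts to $\hB$. The group $H^3(M;\pi)=\Hom(Y,H^3(M))$ acts transitively on their homotopy classes. An element changes the induced map $C\to H^3(M)$ by its restriction to $C$. So there are lifts which induce the given marking. They are polarizations, and they are permuted transitively by $\Hom(Y/C,H^3(M))=\Gamma$. This action is composition with the automorphisms of $\hB$ over $B$ induced by the action of $\Gamma$ on $Y$.

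Hence the marked diffeomorphism classes correspond bijectively to the $\Gamma$-orbits of lifts of $\omega_S$ to $\Omega_8(\hB)$. Let $\hB_0$ be the space defined with $K$ in place of $Y$. The projection $Y\to K$ is $\Gamma$-invariant, so the induced map $\hB_0\to\hB$ sends $[M_0]$ to a lift $\omega_0$ which is fixed by $\Gamma$. We define
$$s(M):=\Psi^{-1}([M]-\omega_0)\in\cQ/\Gamma .$$
By Proposition \ref{kernel} this is well defined and gives a bijection.
\end{proof}

\begin{remark}\rm
If $A=C=H=F=0$, then $\cQ=\Z/2$. Its nonzero element corresponds to the exotic sphere $\Sigma$. Naturality for the maps $i_u$ shows that in general $s(M\sharp\Sigma)$ is obtained from $s(M)$ by adding $(0,0,2u(k_y))$, for any $u\in U$. If $M$ is $3$-connected, take $F=H$. The relations then give $\cQ=\Z/2$ if $p(M)$ is divisible by $4$, and $\cQ=0$ otherwise. This agrees with the inertia groups found in \cite{N}.
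\end{remark}

\section{Products, and manifolds with the homology of $S^2\times S^6\,\sharp\,S^3\times S^5$}

We first identify $\tau$. The rational cohomology of $\hB$ is computed by the algebra $H^*(B;\Q)\otimes\Lambda Y$, with $Y$ in degree $3$ and $dy=k_y$. A cocycle $\zeta\in A\otimes\Lambda^2Y$ therefore gives a number $\langle\zeta,\omega\rangle$ for each $\omega\in\Omega_8(\hB)$. On a polarized manifold this is a sum of cup products if $\zeta\in A\otimes\Lambda^2C$. In general it is an integral of Massey type.

\begin{proposition}\label{products}
Up to a universal sign, $\langle\zeta,\Psi(\tau,\kappa,q)\rangle=\tau(\zeta)$. These numbers determine an element of $\cQ$ modulo torsion.
\end{proposition}

\begin{proof}
Let $f\colon S^2\to B$ and $n,n'\in\pi$. Let $\xi$ be an oriented $4$-plane bundle over $S^2$ with $w_2(\xi)=f^*w$. Then $V=D(\xi)\times D^4$ is a $B$-manifold on which $k$ is null homotopic. Put $W'=S(\xi)\times D^4$ and $W=D(\xi)\times S^3$. Take $z$ to be $n$ times the Thom class of $\xi$, and $z-k$ to be $n'$ times the Thom class of $D^4$. Both classes vanish in $H^4(V;\pi)$, so this defines a double bordism. It has $t(x,y,y')=\langle f^*x,[S^2]\rangle\,n(y)n'(y')$.

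The corner is $S(\xi)\times S^3$. Its lift to $f^*\hB=S^2\times K(\pi,3)$ is given by $\pm na\pm n'a'$, where $a$ and $a'$ are generators coming from the two $3$-spheres. So the value of $xyy'$ on the corner is $\pm(t(x,y,y')-t(x,y',y))$. These examples generate $\cT$ modulo torsion, which proves the formula.

The second statement holds because the $\tau$-component of $b\mapsto r_b$ is the transpose of the differential on $A\otimes\Lambda^2Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wall}]
Choose for $F$ a complement of $S^2A\oplus\Z p$ in $H$. Then $K=0$, $Y=C$ and $\Gamma=0$. The ring isomorphism gives markings of $M$ and $M'$ by the same system. It suffices to show that $\cQ$ is detected by the numbers $xyy'$ and $y\,Sq^2y'$.

The first numbers give $\tau$, by Proposition \ref{products}. Consider the subgroup of $\cQ$ where $\tau=0$. There $\kappa$ is bilinear, and we can remove it by a relation $r_b$ with $b$ supported on $Ap\otimes Y$. What remains is a function $\gamma\in\cP$. The relations with $b$ supported on $Sq^2p\otimes Y$ remove the linear functions. So the order of the subgroup is at most the number of symmetric bilinear forms $Y\times Y\to\Z/2$.

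For $n\in\pi$, the framed manifold $SU(3)$ with the class $na$ represents an element of this subgroup. Its form $y\,Sq^2y'$ is $n(y)n(y')$. These forms generate all symmetric forms. By counting, the numbers $y\,Sq^2y'$ detect the subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Here $A=\Z x$, $C=\Z y_0$, $H=F=0$ and $w=0$. The group $K$ has a basis $y_1,y_2$ with $k_{y_1}=x^2$ and $k_{y_2}=p$. Let $m_0,m_1,m_2$ be the coordinates on $Y$.

The values of $b$ on $x^3\otimes y_i$ and $xp\otimes y_i$ affect only $\tau$ and $\kappa$. They remove $\tau$ and $\kappa(x,y_1)$, and they preserve
$$\alpha=\kappa(x,y_2),\qquad\alpha'=\kappa(x,y_0+y_2).$$
The other relations affect only $q=2\gamma$. They are $m_i(1+m_2)=0$ and $\binom{m_2}2=0$. So $\gamma$ has the normal form
$$\gamma=e_0m_0+e_1m_1+e_2m_2+f\,m_0m_1+c_0\binom{m_0}2+c_1\binom{m_1}2,$$
and $\cQ=(\Z/2)^8$.

Take $M_0=S^2\times S^6$. The change of marking $x\mapsto-x$ is induced by a diffeomorphism of $M_0$ and acts trivially on $\cQ$. It remains to count the orbits of the following three substitutions, which generate the actions of $\Gamma$ and of $\operatorname{Aut}(C)$:
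\begin{itemize}
\item $m_0\mapsto m_0+m_1$ adds $e_0+f$ to $e_1$, and adds $c_0$ to $f$ and to $c_1$;
\item $m_0\mapsto m_0+m_2$ exchanges $\alpha$ and $\alpha'$, and adds $(c_0,f,e_0)$ to $(e_0,e_1,e_2)$;
\item $m_0\mapsto-m_0$ adds $c_0$ to $e_0$.
\end{itemize}
If $c_0=0$, then $e_0$, $f$ and $c_1$ are invariant. For $(e_0,f)=(0,0),(0,1),(1,0),(1,1)$, the quadruples $(\alpha,\alpha',e_1,e_2)$ fall into $12$, $6$, $4$ and $8$ orbits respectively. With the two values of $c_1$ this gives $60$ orbits.

If $c_0=1$, the third substitution and its conjugates change $e_0,e_1,e_2$ arbitrarily. The orbits are then classified by $f+c_1$ and the unordered pair $\{\alpha,\alpha'\}$. This gives $6$ more.
\end{proof}

\section{Computations of some bordism groups}

We use the following known results.
\begin{itemize}
\item[(M)] For $j=4,\dots,9$ the groups $\pi_j^s(K(\Z,4))$ are $\Z,0,0,0,\Z,\Z/2$. The generator in degree $8$ has $z^2=2$. See \cite{Mi}.
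\item[(S1)] $\tilde\Omega_9^{Spin}(K(\Z,4))=\Z/2$, generated by $\eta\times\HP^2$ with $z$ a generator of $H^4(\HP^2)$. See \cite{St}, and also \cite{JU}.
\item[(S2)] On a closed spin $10$-manifold, $z\,Sq^2z=z\,Sq^2p$ for every integral class $z$ of degree $4$. See \cite{St}.
\item[(C)] In degrees $\le9$, $\Omega_*^{Spin^c}$ is torsion free and concentrated in even degrees. In degrees $0,\dots,9$ the groups $\Omega_*^{Spin}$ are $\Z,\Z/2,\Z/2,0,\Z,0,0,0,\Z^2,(\Z/2)^2$. The last two are generated by $\HP^2$ and $Bott$, and by their products with $\eta$. See \cite{Notes}.
\end{itemize}

Since $\pi_9^s(K(\Z,4)\wedge K(\Z,4))=0$, (M) shows that $\pi_9^s(\cK)=\pi/2$. It also shows that the numbers $z_yz_{y'}$ identify $\pi_8^s(\cK)$ with the group of even symmetric forms on $Y$. Our main tool is the Atiyah--Hirzebruch spectral sequence
\begin{equation}\label{AH}
E^2_{i,j}=H_i(B;\pi_j^s(\cK))\ \Longrightarrow\ \Omega_{i+j}(B;\cK).
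\end{equation}
Let $B_2=K(A^*,2)\times BSpin$ be the case $F=0$ of $B$. Then
\begin{equation}\label{split}
\Omega_j(B)=\Omega_j(B_2)\oplus\Omega_j(B_2;K(F^*,4)).
\end{equation}
The fibration $B_2$ depends only on $w$ mod $2$. If $w\ne0$, we may replace $w$ by a primitive element and write $A=\Z w\oplus A'$. Then $B_2=BSpin^c\times K(A'^*,2)$.

\begin{proof}[Proof of Theorem \ref{bordism}\,b) and c)]
In total degree $8$, \eqref{AH} gives an exact sequence
\begin{equation}\label{eight}
0\to\pi_8^s(\cK)\to\Omega_8(B;\cK)\to H_4(B;\pi)\to0 .
\end{equation}
This proves b).

In total degree $9$, \eqref{AH} shows that $\pi_9^s(\cK)\to\Omega_9(B;\cK)$ is onto. For $B=BSpin$ it is an isomorphism by (S1), and the group is generated by multiples of $\eta$. If $w=0$, then $B$ retracts onto $BSpin$ over $BO$, so the map is again an isomorphism. If $w\neq0$, it factors through spin$^c$ bordism, where $\eta=0$. So $\Omega_9(B;\cK)=0$.

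If $w\neq0$, then $\Omega_9(B_2)=0$ by (C). If $w=0$, consider the Atiyah--Hirzebruch spectral sequence for $\tilde\Omega_*^{Spin}(K(A^*,2))$. In odd total degrees $\le9$ its only terms lie in the row of $\Omega_1^{Spin}$. The differentials $d_2$ into and out of this row are dual to $Sq^2$. The operation $Sq^2$ is exact on $\tilde H^*(K(A^*,2);\Z/2)$, by the case of $\CP^\infty$ and the K\"unneth theorem. Hence
\begin{equation}\label{odd}
\tilde\Omega_j^{Spin}(K(A^*,2))=0\qquad\text{for odd }j\le9 .
\end{equation}
The statements about $\Omega_9(B)$ now follow from \eqref{split}, (C) and (S1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bordism}\,a)]
Apply \eqref{eight} with $\pi=F^*$. The second summand of \eqref{split} is detected by $\lambda|_{F\times P}$. The values on $F\times H^4(B_2)$ are arbitrary, and the form on $F$ can be changed by any even form. So the only condition is $\lambda(h,h)\equiv\lambda(h,p+w^2)$. We may therefore assume that $F=0$.

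Suppose that $w\ne0$. A change of the lift $w$ does not affect the statement, so let $w$ be primitive. By (C), $\Omega_8(B_2)$ is torsion free and hence detected by characteristic numbers. We regard $\lambda$ as a linear form $\mu$ on the polynomials of degree $8$ in $A$ and $p$. Condition (A2) says that $\mu(e^{x+w/2}\hat A)\in\Z$ for all $x\in A$, where $\sigma$ is used to evaluate the top term of $\hat A$.

Choose a basis $x_j$ of $A'$. Let $m=\prod x_j^{m_j}$ be a monomial of maximal degree $8-d$ such that $\mu(m\cdot-)$ is nonzero on the polynomials in $w$ and $p$. If there is none, take $m=1$. Apply the iterated differences given by $m$ to (A2). By maximality we get
$$\mu\big(m\,e^{(l+1/2)w}\hat A\big)\in\Z\qquad\text{for all }l\in\Z .$$
The table lists what the cases $l=0,1$ imply for the numbers $\mu(m\cdot-)$. It also lists spin$^c$ manifolds $(X^d,w)$ whose numbers generate all solutions. Here $a$ and $c$ are hyperplane classes.
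$$\begin{array}{c|c|c|l}
d&\text{numbers}&\text{conditions}&\text{generators}\\\hline
0&1&\text{none}&\text{point}\\\hline
2&w&2\mid w&(\CP^1,2c)\colon\ 2\\\hline
4&(w^2,p)&12\mid w^2-p&(\CP^2,c)\colon\ (1,1)\\
&&&(\CP^2,3c)\colon\ (9,-3)\\\hline
6&(w^3,wp)&2\mid w^3,\ 24\mid wp&(\CP^3,2c)\colon\ (8,0)\\
&&&(\CP^3,4c)\colon\ (64,-24)\\
&&&(\CP^1\times\CP^2,2a+c)\colon\ (6,0)\\\hline
8&(w^4,w^2p)&12\mid2w^4-w^2p&(\CP^4,c)\colon\ (1,2)\\
&&&(\CP^2\times\CP^2,a+c)\colon\ (6,0)
\end{array}$$
By subtracting the numbers of a suitable product $X^d\times\prod\CP^{m_j}$ we remove the monomial $m$. This does not affect the other monomials of the same or higher degree. At the end of this process only $p^2$ and $\sigma$ remain, and (A2) reads $224\mid p^2-\sigma$. All such pairs are realized by $\HP^2$ and $Bott$.

Suppose that $w=0$, and put $T=K(A^*,2)$. The equivalence $MSpin^c\simeq MSpin\wedge\Sigma^{-2}\CP^\infty$ gives an exact sequence
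$$\Omega_{j-1}^{Spin}(T\times\CP^\infty)\to\Omega_j^{Spin}(T)\to\Omega_j^{Spin^c}(T)\to\Omega_{j-2}^{Spin}(T\times\CP^\infty).$$
The last map takes the submanifold dual to the canonical class. By \eqref{odd} and (C), the first group vanishes for $j=6,8$. So $\Omega_6^{Spin}(T)$ and $\Omega_8^{Spin}(T)$ are torsion free, for every $A$.

By the case already treated, the given numbers are those of a class in $\Omega_8^{Spin^c}(T)$ for which all numbers involving the canonical class vanish. Its image in $\Omega_6^{Spin}(T\times\CP^\infty)$ has vanishing characteristic numbers and is therefore zero. So the class comes from $\Omega_8^{Spin}(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bordism}\,d)]
We proceed in four steps.

{\em The Wu relations.} We have $v_2=w$ and $v_4=p+w^2$. For an integral class $z$ of degree $4$,
$$Sq^4(xz)=xz^2+x^2Sq^2z,\qquad x^2Sq^2z=Sq^2(x^2z)=wx^2z .$$
This proves \eqref{wu}. Moreover $wz^2=Sq^2(z^2)=0$ mod $2$. So \eqref{wu} with $x=w$ shows that $b(wp\otimes y)$ is even.

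{\em The possible $b$.} The only possible differential on $H_6(B;\pi)$ in \eqref{AH} maps to a quotient of $\pi_9^s(\cK)=\pi/2$. If $w=0$ it vanishes, by c). If $w\neq0$, the classes $b$ which occur form a subgroup of index at most $|\pi/2|$. The condition that all $b(wp\otimes y)$ be even defines a subgroup of exactly this index. So in both cases it is the only condition on $b$.

{\em The solutions with $b=0$.} Stably $\cK\wedge\cK$ is a summand of $\cK\times\cK$. So addition in $\cK$ induces a map $\Omega_{10}(B;\cK\wedge\cK)\to\Omega_{10}(B;\cK)$. By the Cartan and Wu formulas, it sends the element $(t,\vartheta)$ of \eqref{smash} to a class with $b=0$ and
\begin{align*}
t_0(x,y,y')&=t(x,y,y')+t(x,y',y),\\
\vartheta_0(y,y')&=\vartheta(y,y')+\vartheta(y',y)+t(w,y',y).
\end{align*}
These classes satisfy \eqref{four}. By varying $t$ we obtain every even symmetric $t_0$. By varying $\vartheta$ we change $\vartheta_0$ by an arbitrary alternating form. So we obtain all solutions with $b=0$. The same construction, together with (S2), settles the framed case.

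{\em Necessity of \eqref{four}.} Every $B$-manifold is spin$^c$. So we have to show that the homomorphism
$$\phi:=wz^2+2z\,Sq^2z-zwp-2z(Sq^2p+w^3)\colon\ \tilde\Omega_{10}^{Spin^c}(K(\Z,4))\to\Z/4$$
is zero. By the first step, $2\phi=0$.

By \eqref{AH}, the classes with $b=0$ are generated by framed manifolds and one further class, which represents a generator of $H_2(BSpin^c;\pi_8^s(K(\Z,4)))$. For the latter we can take the class of the third step with $wz^2=2$. So by (S2) and the third step, $\phi$ factors through $b$.

By the second step, the image of $b$ is the group of all
$$(zw^3,\ zwp,\ z\,Sq^2p)\in\Z\oplus2\Z\oplus\Z/2 .$$
It suffices to check $\phi=0$ on three elements which generate this group modulo twice itself.
\begin{itemize}
\item The element $(0,0,1)$ is represented by a spin manifold with $w=0$, by the second step. There $\phi=0$ by (S2).
\item For $\CP^5$ with $w=2c$ and $z=c^2$ we have $p=c^2$, $b=(8,2,0)$, $wz^2=2$ and $Sq^2z=0$. So $\phi=2-2-16=0$.
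\item For $\CP^1\times\CP^4$ with $w=2a+c$ and $z=ac$ we have $p=2c^2-2ac$, $b=(1,2,0)$ and $z^2=z\,Sq^2z=0$. So $\phi=-2-2=0$.
\end{itemize}
Thus all the conditions are necessary. By the second and third steps they are also sufficient.
\end{proof}

\end{document}
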